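\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\var}{var}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{The volume spectrum of the unit disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $p$-width of the closed unit disk $B^2$ for every $p$. It is the largest total length of a collection of periodic billiard trajectories whose index, an explicit integer, is at most $p$. In particular, $\omega_5(B^2)=3\sqrt3$ and $\omega_p(B^2)=\pi\sqrt p-\pi+o(1)$. We also determine the third and fourth widths of full ellipses close to $B^2$.
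\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian surface, possibly with boundary. Its volume spectrum $\omega_1(M)\le\omega_2(M)\le\cdots$, studied by Gromov \cite{Gromov}, Guth \cite{Guth}, and Marques and Neves \cite{MN}, is a sequence of min-max values of the length on the space of relative mod 2 cycles. The Weyl law of Liokumovich, Marques and Neves \cite{LMN}, with the constant found by Chodosh and Mantoulidis \cite{CM}, says that
$$\lim_{p\to\infty}\omega_p(M)\,p^{-1/2}=\sqrt{\pi\,\mathrm{area}(M)}.$$

The whole spectrum is known for the round sphere \cite{CM}, for the round projective plane and hemisphere (Marx-Kuo \cite{MK1,MK2}), and for flat tori and their finite quotients (Sun \cite{Sun}). In these examples the boundary is empty or piecewise geodesic. For the unit disk $B^2$, Guth \cite{Guth} proved that $\omega_p\le\pi n$ when $p\le n(n+3)/2$. Donato \cite{Donato} proved that $\omega_1=\omega_2=2$ and $\omega_3=\omega_4=4$, and Donato and Montezuma \cite{DM} showed that $\omega_5>4$. To our knowledge, no other value was known. Chodosh and Cholsaipant \cite{CC} proved that the widths of a convex polygon are sums of lengths of billiard trajectories, and they recorded the corresponding conjecture for smooth domains.

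In this article we compute all the widths of $B^2$. A periodic billiard trajectory in $B^2$ is a diameter or a regular $\{k/q\}$-polygon. The latter has $k$ sides, each subtending the angle $2\pi q/k$, where $k,q$ are coprime and $1\le q<k/2$. A \textit{billiard diagram} $\Gamma$ is a finite, possibly empty, collection of such trajectories, with repetitions allowed. If it consists of $m$ diameters and of polygons $\{k_i/q_i\}$, its length and its \textit{index} are
\begin{align*}
\ell(\Gamma)&=2m+\sum_i 2k_i\sin\frac{\pi q_i}{k_i},\\
I(\Gamma)&=\frac{m(m+1)}2+2m\sum_i q_i+\sum_i(k_i-1)+\sum_{i,j}\min\{q_ik_j,q_jk_i\},
\end{align*}
where the last sum is over all ordered pairs, including $i=j$. We prove (see Theorem \ref{main}): \textit{for every $p\ge1$,}
$$\omega_p(B^2)=\max\{\ell(\Gamma):\Gamma\text{ is a billiard diagram with }I(\Gamma)\le p\}.$$
In particular, the billiard conjecture holds for the disk. The formula also gives the P\'olya-type inequality $\omega_p(B^2)<\pi\sqrt p$ and the second term of the Weyl law (Corollary \ref{weyl}). For a full ellipse $E^2$ close to $B^2$ with diameters $d<D$, Donato showed that $\omega_3,\omega_4\in\{2d,d+D,2D\}$. We prove that $\omega_3=2d$ and $\omega_4=d+D$ (Theorem \ref{ellipse}). We do not compute the higher widths of ellipses.

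The formula was suggested by the ECH capacities of concave toric domains \cite{CCFHR}, together with Ramos' toric description of the Lagrangian bidisk \cite{Ramos}. Its proof uses neither symplectic geometry nor min-max regularity theory. We replace the space of cycles by a space built from chord diagrams, which is stratified by the uncrossing posets of Lam \cite{Lam}. The length is concave on each stratum. This lets us show that the cohomology of the sublevel sets changes only at billiard diagrams $\Gamma$, and only in degrees at least $I(\Gamma)$, which gives the upper bound. For the lower bound we apply the same result to a minimum of several auxiliary lengths, whose critical values correspond to lattice points. Chodosh and Mantoulidis \cite{CM} also compute widths by counting critical values, and Sun's lower bound \cite{Sun} also attaches odd maps into $S^0$ and $S^1$ to lattice points.

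Section \ref{s2} introduces chord diagrams and states the reduction to them (Theorem \ref{reduction}). Section \ref{s3} describes the cohomology of the sublevel sets (Theorem \ref{morse}). In Section \ref{s4} we compute the widths, and in Section \ref{s5} (Appendix) we prove the reduction.

\section{Preliminaries}\label{s2}

We write $S=\partial B^2=\R/2\pi\Z$ and $\N_0=\{0,1,\dots\}$. Cohomology is \v{C}ech cohomology with $\Z_2$ coefficients, and $H_c^*$ denotes compact supports. The symbol $[\,\cdot\,]$ equals $1$ if the enclosed statement is true and $0$ otherwise.

\subsection{Sweepouts}

A relative mod 2 cycle in $B^2$ is the relative boundary of exactly two sets of finite perimeter, which are complementary. Hence a flat continuous family $\Phi$ of cycles, parametrized by a finite complex $X$, determines a double cover $\widetilde X\to X$ and a class $\lambda\in H^1(X)$. The family is a \textit{$p$-sweepout} if $\lambda^p\ne0$. The \textit{$p$-width} $\omega_p$ is the infimum of $\sup_X\mathbf M(\Phi)$ over the $p$-sweepouts with no concentration of mass. It is enough to use sweepouts that are continuous in the mass norm \cite[Cor.~2.13]{LMN}.

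For a compact metric space $Y$ with a double cover $\widetilde Y$, let $\ind Y$ be the least $k\geq 0$ such that $\lambda^k=0$ on $Y$. Equivariant maps are called \textit{odd}. We use three standard facts.
\begin{itemize}
\item An odd map $\widetilde Y\to\widetilde Y'$ gives $\ind Y\le\ind Y'$, with equality if it induces an isomorphism $H^*(Y')\to H^*(Y)$.
\item If $Z:\widetilde Y\to\R^k$ is continuous and odd, then
\begin{equation}\label{LS}
\ind Y\le\ind\{Z=0\}+k.
\end{equation}
\item (Carrier lemma) Let an involution act freely on the cells of a finite regular cell complex. Assign to each cell a contractible subset of a space with involution, equivariantly and monotonically under inclusion of cells. Then some odd map sends each cell into its subset.
\end{itemize}

\subsection{Chord Diagrams}

\begin{definition}
A \textit{diagram} $A$ is a finite multiset of chords of $B^2$. A chord $c$ subtends an angle $t_c\in(0,\pi]$. For $a,b\in S$ that are not endpoints of $A$, let $r_A(a,b)$ be the number of chords separating $a$ from $b$. We write $A\le B$ if $r_B-r_A$ is nonnegative and even almost everywhere. A \textit{colouring} of $A$ is one of the two functions $T:S\to\{\pm1\}$ with $T(a)T(b)=(-1)^{r_A(a,b)}$.
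\end{definition}

Fix $K\in\N$, and let $\cD$ be the set of diagrams with at most $K$ chords, with the $L^1$ topology of $r_A$. Convergence means convergence of the chords, which may shrink to points and disappear, so $\cD$ is compact. Comparable diagrams have the same colourings. If $A\le B$, the endpoints of $A$, counted with multiplicity, are among those of $B$. Hence the chains in $\cD$ have bounded length.

\begin{definition}
Let $C=C^K$ be the space of nondecreasing maps $\gamma:[0,1]\to\cD$ modulo null sets, with the $L^1$ topology of $(\eta,a,b)\mapsto r_{\gamma(\eta)}(a,b)$. Thus $\gamma$ is a finite chain with positive weights, and $\tp\gamma$ denotes its largest element. The choice of a colouring defines a double cover $\widetilde C$. For $\varphi:\cD\to\R$ continuous and nondecreasing, put
$$C_{\varphi\le L}=\{\gamma\in C:\varphi(\tp\gamma)\le L\}.$$
\end{definition}

These spaces are compact. For $t\in[0,\pi]$ define
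\begin{equation}\label{R}
R_A(t)=\sum_{c\in A}\min\{t,t_c\}=\frac12\int_S r_A(a,a+t)\,da.
\end{equation}
This function is concave, nondecreasing and $K$-Lipschitz in $t$. If $f$ is concave and continuous on $[0,\pi]$, smooth on $(0,\pi]$, and $f(0)=f'(\pi)=0$, then
\begin{equation}\label{fR}
\sum_{c\in A}f(t_c)=-\int_0^\pi R_A(t)f''(t)\,dt.
\end{equation}
The choice $f(t)=2\sin(t/2)$ gives the total length $\ell(A)$.

\subsection{Planar Metrics and Matchings}\label{planar}

Let $V\subset S$ be a finite set with signs $s:V\to\{\pm1\}$. Denote by $\cM(V)$ the set of integer pseudometrics $r$ on $V$ with $(-1)^{r(a,b)}=s(a)s(b)$ that satisfy Kalmanson's inequality
\begin{equation}\label{Kal}
r(a_1,a_3)+r(a_2,a_4)\ge r(a_1,a_2)+r(a_3,a_4)
\end{equation}
for all $a_1,a_2,a_3,a_4$ in cyclic order. It is ordered pointwise. We need the following facts (compare \cite{CF}).
\begin{itemize}
\item[(P1)] Take a connected graph embedded in $B^2$ with signed vertices, including $V$. Give each edge a weight in $\N_0$ that is odd exactly when its ends have different signs. Then the path metric lies in $\cM(V)$, because paths from $a_1$ to $a_3$ and from $a_2$ to $a_4$ must meet.
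\item[(P2)] Choose a point in each gap $(a_i,a_{i+1})$ of $V$. Each $r\in\cM(V)$ equals $r_A|_V$ for a unique diagram $A$ with endpoints at those points. The chord joining the gaps $i$ and $j$ has multiplicity
$$\tfrac12\big(r(a_i,a_j)+r(a_{i+1},a_{j+1})-r(a_i,a_{j+1})-r(a_{i+1},a_j)\big).$$
In particular, every $r$ arises as in (P1), from a graph dual to $A$.
\item[(P3)] If $a,b$ are adjacent in $V$, adding an edge $ab$ of weight $[s(a)\ne s(b)]$ defines an order-preserving retraction $e_{ab}\le\mathrm{id}$ of $\cM(V)$ onto $\{r(a,b)\le1\}$.
\end{itemize}

Let $P_n$ be the set of perfect matchings of $2n$ distinct points of $S$, viewed as diagrams, and let $\cro(\tau)$ be the number of crossing pairs of $\tau\in P_n$. Lam \cite{Lam,Lam2} identified the uncrossing order on $P_n$ with an induced subposet of the dual affine Bruhat order. By the rank criterion for that order \cite[Th.~8.3.7]{BB}, it coincides with our order $\le$. So $P_n$ is graded by $\cro$ and has a greatest element, and $\tau$ covers $\tau'$ exactly when $\tau'$ results from resolving one crossing of $\tau$ and $\cro(\tau')=\cro(\tau)-1$.

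\begin{theorem}[Hersh and Kenyon \cite{HK}]\label{CW}
$P_n$ is the face poset of a regular cell complex. Thus, in the order complex $|P_n|$, the weighted chains with largest element $\tau$ form an open cell $e_\tau$ of dimension $\cro(\tau)$.
\end{theorem}

Let $\Sigma$ be an order-convex subset of $P_n$, or of a symmetric group with the Bruhat order. We write $H^*(\Sigma)$ for the cohomology of the complex with basis $\Sigma$, graded by rank, in which the coboundary of an element is the sum of the elements of $\Sigma$ covering it. We call $\Sigma$ \textit{acyclic} if $H^*(\Sigma)=0$. For $\Sigma\subset P_n$ we have $H^*(\Sigma)=H_c^*(\bigcup_{\tau\in\Sigma}e_\tau)$.

\subsection{Reduction Theorem}

A full ellipse is isometric to $B^2$ with the norm $\|\cdot\|$ of some inner product. In the next theorem, which is proved in the Appendix, $\omega_p$ and $\ell$ may be measured with any such norm.

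\begin{theorem}\label{reduction}
For every $p\ge1$,
$$\omega_p=\inf\{L:\ \ind C^K_{\ell\le L}>p\ \text{ for some }K\}.$$
\end{theorem}

\section{Billiard Diagrams}\label{s3}

In this section we show that billiard diagrams play the role of critical points on $C$, and that $I$ bounds their Morse index from below. We regard a billiard diagram as the multiset of its chords, and call its diameters and polygons its \textit{components}.

\subsection{Formulas for the Index}

Let $\cro(\Gamma)$ be the number of pairs of chords of $\Gamma$ that cross in the open disk after the components are rotated into general position. For $j\in\N_0$, let $H_\Gamma(j)$ be the sum of the angles $t_c$ of all but the $j$ longest chords. Equivalently,
\begin{equation}\label{H}
H_\Gamma(j)=\max_{0\le t\le\pi}\big(R_\Gamma(t)-tj\big).
\end{equation}

\begin{lemma}\label{index}
If a billiard diagram $\Gamma$ has $n$ chords and $s$ components, then
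$$I(\Gamma)=2n-s+\cro(\Gamma)=\#\{(j,l)\in\Z\times\N_0:\ 2\pi l<H_\Gamma(|j|)\}.$$
\end{lemma}

\begin{proof}
The arcs subtended by the sides of a $\{k/q\}$-polygon cover $S$ exactly $q$ times. So a generic chord that is at least as long as the sides crosses $2q$ of them. Also, the polygon has $k(q-1)$ self-crossings. Therefore
$$\cro(\Gamma)=\binom m2+2m\sum_i q_i+\sum_{i,j}\min\{q_ik_j,q_jk_i\}-\sum_i k_i.$$
Since $2n-s=m+\sum_i(2k_i-1)$, the first equality follows.

Put $\cA(\Gamma)=\frac1{2\pi}\sum_{c,c'}\min\{t_c,t_{c'}\}$, summed over all ordered pairs of chords. Then $\cA(\Gamma)=\frac1{2\pi}\sum_{j\in\Z}H_\Gamma(|j|)$, and
\begin{equation}\label{area}
I(\Gamma)=\cA(\Gamma)+\frac m2+\sum_i(k_i-1).
\end{equation}
The number of lattice points is $\sum_{j\in\Z}\lceil H_\Gamma(|j|)/2\pi\rceil$. Rounding up adds $1/2$ for the $m$ values $j=m-1,m-3,\dots,1-m$. As the sides of a $\{k/q\}$-polygon are removed one by one, it adds each of $1/k,\dots,(k-1)/k$ once for each sign of $j$. The total is \eqref{area}.
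\end{proof}

\subsection{Orderings at a Vertex}

Let $J=(J_1>\dots>J_n)$ be a list of real numbers with sum zero. We grade its orderings by the number of \textit{inversions}, that is, of pairs in which the smaller entry comes first. Let $X(J)$ be the set of orderings whose partial sums are all nonnegative. It is a lower set in the Bruhat order. Signed counts of such orderings were studied by Ehrenborg, Morel and Readdy \cite{EMR}. We need the following cohomological statement.

\begin{lemma}\label{vertex}
If $H^k(X(J))\ne0$, then some ordering with $k$ inversions is a concatenation of blocks of the form $(a,-a)$ with $a>0$, or $(0)$.
\end{lemma}

\begin{proof}
We first note that a lower set is acyclic if it is invariant under the exchange of two consecutive values $J_i,J_{i+1}$. Indeed, the projection to the cosets of this transposition preserves the order \cite[Prop.~2.5.1]{BB}. It therefore filters the complex with acyclic two-term quotients.

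Call $J$ \textit{generic} if no proper nonempty sublist has sum zero. We reduce to generic lists by a filtration of Harder--Narasimhan type. Take $v\in\R^n$ whose means $\bar v_U$ over the nonempty sets $U\subset\{1,\dots,n\}$ are distinct. Given $\sigma\in X(J)$, mark the point $(\#U,\sum_Uv_i)$ for each initial segment $U$ of $\sigma$ with $\sum_UJ_i=0$. The vertices of the lower convex hull of these points cut $\sigma$ into blocks $U_1,\dots,U_h$ with zero sums and increasing means $\bar v_{U_i}$. For small $\varepsilon>0$, the orderings with given blocks form the product
\begin{equation}\label{HN}
X(J^{U_1})\times\dots\times X(J^{U_h}),\qquad J^U=\big(J_i+\varepsilon(v_i-\bar v_U)\big)_{i\in U},
\end{equation}
and each $J^U$ is generic. Going down a cover strictly increases the partial sums whose initial segments change, so it can only delete marked points. Hence either the hull rises or the blocks stay the same. Filtering by the area under the hull, we get quotients that are direct sums of the complexes \eqref{HN}, shifted by the inversions between blocks.

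A list of length at most two has exactly one allowed ordering. So it remains to prove that $X(J)$ is acyclic when $J$ is generic and $n\ge3$. We use induction on $n$. Let $Q$ be the open cone of all lists, which has dimension $n-1\ge2$, and let $Q_0$ be the proper linear subspace given by $J_i=-J_{n+1-i}$ for all $i$. If $J\in Q\setminus Q_0$, every partition into blocks of sum zero has a block of length at least three. By induction, only the partition with one block contributes. Thus $H^*(X(J))\cong H^*(X(J'))$ for every generic $J'$ near $J$, and the cohomology is constant on each component of $Q\setminus Q_0$.

Each component has a facet in some wall $J_i=J_{i+1}$. Since $n\ge3$, no proper subsum vanishes identically on this wall. Near a general point of the facet, $X(J)$ is therefore invariant under the exchange of $J_i$ and $J_{i+1}$, and so it is acyclic.
\end{proof}

\subsection{Cohomology of the Sublevel Sets}

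\begin{definition}
A function $\varphi:\cD\to\R$ is \textit{admissible} if
$$\varphi(A)=G\Big(\sum_{c\in A}f_1(t_c),\dots,\sum_{c\in A}f_h(t_c)\Big),$$
where $G:\R^h\to\R$ is concave and nondecreasing in each variable, and each $f_i$ is continuous and concave on $[0,2\pi]$ with $f_i(0)=0$ and $f_i(2\pi-t)=f_i(t)$. It is \textit{regular} if, in addition, $G$ is smooth with positive partial derivatives, and each $f_i$ is smooth on $(0,2\pi)$ with $f_i''<0$ and $f_i'(0^+)=+\infty$.
\end{definition}

The length $\ell$ and the functions $A\mapsto R_A(t)-u$ are admissible. So are minima and convex combinations of admissible functions. Every admissible function is a uniform limit of regular ones: smooth the data, add $\varepsilon\sqrt{t(2\pi-t)}$ to each $f_i$, and add a small linear function to $G$. By \eqref{R} and \eqref{fR}, regular functions are strictly increasing on $\cD$, so admissible functions are nondecreasing. An admissible function takes finitely many values on the billiard diagrams in $\cD$.

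\begin{theorem}\label{morse}
We have $\ind C>2K$. Moreover, if $\varphi$ is admissible, $\alpha<\beta$ and $H^k(C_{\varphi\le\beta},C_{\varphi\le\alpha})\ne0$, then there is a billiard diagram $\Gamma\in\cD$ with
$$\alpha<\varphi(\Gamma)\le\beta\qquad\text{and}\qquad I(\Gamma)\le k.$$
\end{theorem}

\begin{proof}
\textbf{Step 1:} \textit{Removing multiple endpoints.}

Let $C_n\subset C$ consist of the chains whose colourings have exactly $2n$ jumps. Let $B_n\subset C_n$ consist of those whose diagrams have no multiple endpoint. Both are proper over the space of sets of $2n$ distinct points of $S$, and $B_n$ is a bundle with fibre $|P_n|$.

Among the diagrams below a given $A$ that have no multiple endpoint, there is a greatest one, $\kappa(A)$. To obtain it, take a point in each arc between endpoints of $A$, apply (P3) to all adjacent pairs, and use (P2). Now consider
$$\{(\gamma',\gamma)\in B_n\times(C_n\cap C_{\varphi\le L}):\ \gamma'(\eta)\le\gamma(\eta)\text{ for a.e. }\eta\}.$$
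Its projections to $B_n\cap C_{\varphi\le L}$ and $C_n\cap C_{\varphi\le L}$ are proper and onto. The fibre over $\gamma'$ has the least element $\gamma'$, and the fibre over $\gamma$ has the greatest element $\kappa\circ\gamma$. These fibres are contractible: two pointwise comparable maps are joined by using the smaller on $[0,\eta]$ and the larger on $[\eta,1]$. By the Vietoris--Begle theorem, both projections induce isomorphisms on $H^*_c$. Composing with the diagonal, so does the inclusion $B_n\cap C_{\varphi\le L}\subset C_n\cap C_{\varphi\le L}$.

The same argument shows that each fibre of the map $\gamma\mapsto\pm T$ has the cohomology of some $|P_n|$, that is, of a point. Hence $C$ has the same index as the space of colourings with at most $2K$ jumps, modulo sign. Taking signs of trigonometric polynomials of degree at most $K$ gives an odd map from the sphere $S^{2K}$ to these colourings. So $\ind C>2K$.

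Filter $C$ by $n$. The hypothesis gives $H^k_c(B_n\cap C_{\varphi\le\beta}\setminus C_{\varphi\le\alpha})\ne0$ for some $n\le K$. If $n=0$, the empty diagram is the required $\Gamma$. Assume $n\ge1$.

\medskip
\textbf{Step 2:} \textit{Passing to a finite complex.}

Let $\Delta=\{0=x_1\le x_2\le\dots\le x_{2n}\le2\pi\}$. For $x\in\Delta$ and $\tau\in P_n$, let $A(x,\tau)$ be the diagram that joins the points $x_i$ according to $\tau$, with degenerate chords deleted. The function $\varphi_\tau(x)=\varphi(A(x,\tau))$ is continuous and concave in $x$, and nondecreasing in $\tau$. Put $M(\tau)=\max_\Delta\varphi_\tau$ and
$$O_L=\bigcup_\tau\{x\in\operatorname{int}\Delta:\varphi_\tau(x)>L\}\times e_\tau,\qquad O'_L=\operatorname{int}\Delta\times\bigcup_{M(\tau)>L}e_\tau.$$
The set $O_L$ is open in $O'_L$. Over each cell, this inclusion comes from a nonempty open convex subset of $\operatorname{int}\Delta$. So extension by zero is an isomorphism $H_c^*(O_L)\to H_c^*(O_L')$, compatible with changes of $L$. The long exact sequences and Theorem \ref{CW} give
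$$H_c^{i+2n-1}(O_\alpha\setminus O_\beta)\cong H^i(\{\tau:\alpha<M(\tau)\le\beta\}).$$
The set $B_n\cap C_{\varphi\le\beta}\setminus C_{\varphi\le\alpha}$ is the quotient of $S\times(O_\alpha\setminus O_\beta)$ by the free action of $\Z_{2n}$ that relabels the endpoints. By the spectral sequence of this covering, the group above is nonzero for some $i$ with
\begin{equation}\label{deg}
i+2n-1\le k.
\end{equation}

Approximate $\varphi$ by a regular function and increase $\alpha,\beta$ slightly. This can be done without changing the set $\{\alpha<M\le\beta\}$ or the set of billiard diagrams with $\alpha<\varphi\le\beta$. So we may assume that $\varphi$ is regular. Filtering by $M$, we find $u\in(\alpha,\beta]$ such that $\Sigma=\{\tau:M(\tau)=u\}$ has $H^i(\Sigma)\ne0$.

\medskip
\textbf{Step 3:} \textit{The maximum points.}

For $\tau\in\Sigma$ let $\Lambda_\tau=\{x\in\Delta:\varphi_\tau(x)=u\}$. No chord degenerates on $\Lambda_\tau$, since $f_j'(0^+)=+\infty$. By strict concavity, $\Lambda_\tau$ is the convex polytope obtained by prescribing the difference of the endpoints of each chord. If $\tau'\le\tau$ in $\Sigma$ and $x\in\Lambda_{\tau'}$, then $x\in\Lambda_\tau$, and strict monotonicity gives $A(x,\tau')=A(x,\tau)$. Hence the complex of $\Sigma_x=\{\tau\in\Sigma:x\in\Lambda_\tau\}$ is the direct sum of the complexes of the sets
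$$\Sigma_{x,\Gamma}=\{\tau\in\Sigma_x:A(x,\tau)=\Gamma\}.$$

Fix a diagram $\Gamma$ for which this set is nonempty. Put $f=\sum_j(\partial_jG)f_j$, with the derivatives of $G$ evaluated at $\Gamma$. Let $\tau\in P_n$ satisfy $A(x,\tau)=\Gamma$, and let $t_j\in(0,2\pi)$ be the counterclockwise angle from $x_j$ to its partner. Then $\partial\varphi_\tau/\partial x_j=-f'(t_j)$, which we call the \textit{force} of this endpoint. It is strictly increasing in $t_j$ and changes sign under $t_j\mapsto2\pi-t_j$. The endpoints located at a given vertex of $\Gamma$ form a cyclic interval of indices. By concavity and rotation invariance, $\tau\in\Sigma_{x,\Gamma}$ if and only if, at every vertex, the forces taken in order have nonnegative partial sums and total zero.

\medskip
\textbf{Step 4:} \textit{If $H^j(\Sigma_{x,\Gamma})\ne0$, then $\Gamma$ is a billiard diagram and $j=\cro(\Gamma)$.}

A matching $\tau$ with $A(x,\tau)=\Gamma$ is determined by a word of forces at each vertex, together with a permutation for each repeated chord, which tells how its copies are joined. Two chords with exactly one common vertex cross in $\tau$ precisely when their forces form an inversion there. So $\cro(\tau)$ is the number of interior crossings of $\Gamma$, plus the inversions of the words, plus the inversions of the permutations. Resolving a crossing preserves $\Gamma$ exactly when it exchanges two endpoints at the same vertex.

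Suppose that some chord is repeated. The condition of Step 3 involves only the words. Filtering by their inversions, we get quotients that are sums of products of full symmetric groups, at least one of them nontrivial. These are acyclic by the first paragraph of the proof of Lemma \ref{vertex}.

So no chord is repeated. Then the complex is, up to a shift, the tensor product over the vertices of complexes $X(J)$. By Lemma \ref{vertex}, the forces at each vertex are symmetric about zero. This is the law of reflection, so $\Gamma$ is a billiard diagram. The lemma also gives $j=\cro(\tau)$ for a matching whose words are concatenations of blocks $(a,-a)$ and $(0)$. Two blocks $(a,-a)$, $(b,-b)$ produce two inversions, and $(a,-a)$, $(0)$ produce one, in either order. These are the crossings created by slightly rotating the components. Hence $j=\cro(\Gamma)$.

\medskip
\textbf{Step 5:} \textit{Conclusion.}

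Triangulate $\Delta$ so that all the $\Lambda_\tau$ are subcomplexes. Form the double complex spanned by the pairs $(\tau,\sigma)$, where $\tau\in\Sigma$ and $\sigma$ is a simplex of $\Lambda_\tau$, placed in degree $\cro(\tau)-\dim\sigma$. Its differential is the coboundary in $\tau$ plus the boundary in $\sigma$. Each $\Lambda_\tau$ is contractible, so its cohomology is $H^*(\Sigma)$.

Filtering by $\dim\sigma$ instead, we find a simplex $\sigma$ with $H^{i+\dim\sigma}(\Sigma_x)\ne0$ for $x$ in its interior, where the poset $\Sigma_x$ does not depend on $x$. Choose $\tau$ in a connected component of this poset with nonzero cohomology in that degree. By Step 4, for all such $x$, the diagram $\Gamma=A(x,\tau)$ is a billiard diagram with $\cro(\Gamma)=i+\dim\sigma$. Its angles $t_c$, and so its number $s$ of components, do not depend on $x$. Such diagrams can move only by rotating their components, and $x_1=0$ is fixed. Thus $\dim\sigma\le s-1$. By Lemma \ref{index} and \eqref{deg},
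$$I(\Gamma)=2n-s+i+\dim\sigma\le i+2n-1\le k.\qedhere$$
\end{proof}

\begin{corollary}\label{signs}
If $\varphi,\varphi'$ are admissible and $\varphi(\Gamma)\varphi'(\Gamma)>0$ for every billiard diagram $\Gamma\in\cD$, then $\ind C_{\varphi\le0}=\ind C_{\varphi'\le0}$.
\end{corollary}

\begin{proof}
Let $\psi$ lie on the segment from $\varphi$ to $\varphi'$. For some $\eta>0$ we have $|\psi|>\eta$ on all billiard diagrams in $\cD$. By Theorem \ref{morse}, $C_{\psi\le-\eta}$ and $C_{\psi\le\eta}$ have the same index. If $|\psi'-\psi|\le\eta$, then $C_{\psi'\le0}$ lies between them. So the index is locally constant along the segment.
\end{proof}

\section{The Widths of the Disk}\label{s4}

\subsection{Counting Lattice Points}

The lower bounds for the widths come from the following estimate.

\begin{proposition}\label{count}
Let $t_1,\dots,t_h\in(0,\pi)$ be irrational multiples of $\pi$, and let $u_i\in\R\setminus(t_i\N_0+2\pi\N_0)$. For $\varphi(A)=\min_i\,(R_A(t_i)-u_i)$ and every $K$,
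$$\ind C_{\varphi\le0}\le\#\{(j,l)\in\Z\times\N_0:\ t_i|j|+2\pi l<u_i\text{ for some }i\}.$$
\end{proposition}

\begin{proof}
Both sides vanish when all the $u_i$ are negative. We raise the $u_i$ one at a time. A billiard diagram has $R_\Gamma(t_i)=t_ij+2\pi l$, where $j$ is the number of its chords with $t_c>t_i$ and $2\pi l=H_\Gamma(j)$, with $l\in\N_0$. By Corollary \ref{signs}, the index can change only when some $u_i$ passes a value $v=t_ij+2\pi l$. By irrationality, $v$ determines $(j,l)\in\N_0^2$.

Write $t=t_i$, and let $\varphi^-$ and $\varphi^+$ correspond to $u_i=v-\varepsilon$ and $u_i=v+\varepsilon$, for small $\varepsilon>0$. We may assume that some billiard diagram $\Gamma\in\cD$ has $\varphi^-(\Gamma)>0>\varphi^+(\Gamma)$. Then $j\le K$, and \eqref{H} gives $t_{i'}j+2\pi l\ge R_\Gamma(t_{i'})>u_{i'}$ for $i'\ne i$. So the points $(\pm j,l)$ are counted for $\varphi^+$ and not for $\varphi^-$. It suffices to show that the index grows by at most $2$, and by at most $1$ if $j=0$.

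Fix a small $\delta>0$, independent of $\varepsilon$, and put
$$\psi(A)=\min\{\varphi^-(A),\ R_A(t-\delta)-v+j\delta+\varepsilon,\ R_A(t+\delta)-v-j\delta+\varepsilon\}.$$
Consider a billiard diagram $\Gamma\in\cD$ with $\varphi^-(\Gamma)>0$. Only finitely many functions $R_\Gamma$ occur. So either $R_\Gamma(t)=v$ and $R_\Gamma(t\pm\delta)=v\pm j\delta$, or $R_\Gamma(t)>v+K\delta$. In both cases $\psi(\Gamma)>0$. Corollary \ref{signs} gives $\ind C_{\psi\le0}=\ind C_{\varphi^-\le0}$. Also, every diagram with $\psi>0\ge\varphi^+$ lies in the open set
$$W_\varepsilon=\{A\in\cD:\ R_A(t\pm\delta)>v\pm j\delta-\varepsilon,\ \ R_A(t)<v+2\varepsilon\}.$$

As $\varepsilon\to0$, the closures of these sets decrease to a compact set $W_0$. By concavity, each $A\in W_0$ has $R_A(t')=v+j(t'-t)$ for $|t'-t|\le\delta$. Thus $A$ has $j$ \textit{long} chords, with $t_c\ge t+\delta$, and its other chords are \textit{short}, with $t_c\le t-\delta$. This splitting persists near $W_0$. Let $\theta_1,\dots,\theta_{2j}$ be the endpoints of the long chords, and let $N(\theta)$ be the number of short chords whose minor arc contains $\theta$. Given a colouring $T$, choose the sign of
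$$\pm4^j\prod_{k=1}^{2j}\sin\frac{\theta-\theta_k}2$$
so that this trigonometric polynomial has the sign of $(-1)^{N(\theta)}T(\theta)$. Let $z(A,T)$ be its Fourier coefficient of order $j$. Near $W_0$, the function $z$ is continuous, has modulus one, and is odd in $T$. It is real if $j=0$.

We claim that $z(A,T)=z(B,T)$ whenever $A\le B$ both lie in $W_0$. By \eqref{R}, $r_A=r_B$ almost everywhere on the band $|b-a-t|<\delta$. On this band,
$$r_A(a,b)=\#\{k:\theta_k\in(a,b)\}+N(a)+N(b).$$
If $\nu$ is the sum of the unit masses at the $\theta_k$, the derivatives of this function in $b$ and in $a$ are $N'+\nu$ and $N'-\nu$. So it determines $\nu$, and then $N$. This proves the claim.

By compactness, for small $\varepsilon$ we have $|z(A,T)-z(B,T)|<1$ for all comparable $A,B\in W_\varepsilon$. Let $\chi\ge0$ be continuous on $\cD$ and positive exactly on $W_\varepsilon$. The function
$$Z(\gamma,T)=\int_0^1\chi(\gamma(\eta))\,z(\gamma(\eta),T)\,d\eta$$
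is continuous and odd on $\widetilde C$, and it is nonzero when $\tp\gamma\in W_\varepsilon$. So its zero set in $C_{\varphi^+\le0}$ lies in $C_{\psi\le0}$, and \eqref{LS} finishes the proof.
\end{proof}

\subsection{The Widths of $B^2$}

\begin{theorem}\label{main}
For every $p\ge1$,
$$\omega_p(B^2)=\max\{\ell(\Gamma):\Gamma\text{ is a billiard diagram with }I(\Gamma)\le p\}.$$
\end{theorem}

\begin{proof}
Let $L$ be the right side, which is a maximum of finitely many numbers, and take $K\ge p$. By Theorem \ref{morse}, $H^p(C,C_{\ell\le L})=0$ and $\lambda^p\ne0$ on $C$. Hence $\lambda^p\ne0$ on $C_{\ell\le L}$, and Theorem \ref{reduction} gives $\omega_p\le L$.

Conversely, let $I(\Gamma)\le p$ and $L'<\ell(\Gamma)$, and fix any $K$. In Proposition \ref{count}, choose the $t_i$ sufficiently dense in $(0,\pi)$ and each $u_i$ slightly below $R_\Gamma(t_i)$. The functions $R_A$ are $K$-Lipschitz, so by \eqref{fR}, $\varphi(A)>0$ implies $\ell(A)>L'$. That is, $C_{\ell\le L'}\subset C_{\varphi\le0}$. By \eqref{H}, every lattice point counted in the proposition satisfies $2\pi l<H_\Gamma(|j|)$. Lemma \ref{index} then gives $\ind C_{\ell\le L'}\le I(\Gamma)\le p$. Since $K$ is arbitrary, $\omega_p\ge L'$.
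\end{proof}

The first twenty widths are as follows. The fifth is the perimeter of the inscribed equilateral triangle.
$$\begin{array}{c|cccccc}
p&1,2&3,4&5&6,7&8,9&10,11\\ \hline
\omega_p&2&4&3\sqrt3&6&2+3\sqrt3&8
\end{array}$$
$$\begin{array}{c|cccccc}
p&12,13&14&15&16&17,18&19,20\\ \hline
\omega_p&4+3\sqrt3&4+4\sqrt2&10&6\sqrt3&6+3\sqrt3&6+4\sqrt2
\end{array}$$

The next expansion is analogous to a result of Hutchings \cite{Hutchings} on ECH capacities.

\begin{corollary}\label{weyl}
For all $p\geq 1$ we have $\omega_p(B^2)<\pi\sqrt p$. As $p\to\infty$,
$$\omega_p(B^2)=\pi\sqrt p-\pi+o(1).$$
\end{corollary}

\begin{proof}
For $a>0$ let $\theta_a(x)=\frac1\pi\arccos(x/a)$ on $[0,a]$ and $\theta_a=0$ on $[a,\infty)$. Put $h_a(x)=\int_x^\infty\theta_a$. Then
$$\int_0^\infty2h_a=\int_0^\infty2x\theta_a=\frac{a^2}4,\qquad\int_0^\infty2\sin\pi\theta_a=\frac{\pi a}2.$$

For $t\in[0,\pi]$, let $R(t)$ be the minimum of $tj+2\pi l$ over $j,l\in\N_0$ with $l\ge h_a(j)$. This function is concave and piecewise linear, with slopes in $\N_0$ and $R(0)=0$. Each corner is at a point $2\pi q/k$ with $q,k$ coprime, and there the slope drops by a multiple of $k$. Hence $R=R_\Gamma$ for a billiard diagram $\Gamma$. Minimizing over real $j$ gives $R(t)\ge2a\sin(t/2)$, so $\ell(\Gamma)\ge\pi a/2$ by \eqref{fR}. By \eqref{H} and Lemma \ref{index},
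$$I(\Gamma)\le\sum_{j\in\Z}\lceil h_a(|j|)\rceil=\frac{a^2}4+a+o(a).$$
Here we used the trapezoidal rule, and the equidistribution modulo one of $h_a(j)=ah_1(j/a)$, $0\le j<a$, as $a\to\infty$. The latter follows from $h_1''>0$ by van der Corput's second derivative test. For fixed $\varepsilon>0$ and large $p$ we may therefore take $a=2\sqrt p-2-\varepsilon$. This gives $\omega_p\ge\pi\sqrt p-\pi-o(1)$.

Now let $\Gamma$ realize $\omega_p$, and put $a=2\sqrt p$. Let $2\pi\theta(x)$ be the angle of the $\lceil x\rceil$-th longest chord of $\Gamma$, or $0$ if there is none. Then $\cA(\Gamma)=\int2x\theta$ and $\ell(\Gamma)=\int2\sin\pi\theta$. The unique maximum point of $y\mapsto2\sin\pi y-2\pi xy/a$ on $[0,\frac12]$ is $\theta_a(x)$. Integrating in $x$, we get
\begin{equation}\label{Leg}
\ell(\Gamma)\le\frac{\pi\cA(\Gamma)}a+\frac{\pi a}4.
\end{equation}
Since $\cA(\Gamma)<p$, this gives $\omega_p<\pi\sqrt p$. By the lower bound, the two sides of \eqref{Leg} differ by $O(1)$. So $\theta(ax)\to\theta_1(x)$ in measure on $(0,1)$. Let $k_c$ be the denominator of $t_c/2\pi$. As $\theta_1$ is positive and strictly decreasing there, for each $k_0$ at least $a-o(a)$ chords have $k_c>k_0$. By \eqref{area},
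$$p-\cA(\Gamma)\ge\sum_{c}(1-1/k_c)\ge a-o(a).$$
Inserting this in \eqref{Leg} gives $\omega_p\le\pi\sqrt p-\pi+o(1)$.
\end{proof}

\subsection{The Third and Fourth Widths of $E^2$}

\begin{theorem}\label{ellipse}
If $E^2$ is a full ellipse sufficiently close to $B^2$, with diameters $d<D$, then $\omega_3(E^2)=2d$ and $\omega_4(E^2)=d+D$.
\end{theorem}

\begin{proof}
By the main theorem of \cite{Donato}, both widths lie in $\{2d,d+D,2D\}$. So it is enough to show that $\omega_3<d+D$ and $2d<\omega_4<2D$. After scaling, $E^2$ is $B^2$ with the norm $\|v\|^2=(1+\varepsilon)^2v_1^2+v_2^2$, so that $d=2$ and $D=2+2\varepsilon$.

For the upper bounds we use the sweepouts by zero sets (see \cite{Guth,Donato}) of the spaces
$$\mathrm{span}\{1,x,y,3x^2-y^2\}\quad\text{and}\quad\mathrm{span}\{1,x,y,x^2-y^2,xy\}.$$
We claim that each zero set has Euclidean length at most $4$ in $B^2$, with equality only for a pair of diameters. This is clear for lines. The tangent directions of a branch of one of these hyperbolas lie in an open interval of length at most $2\pi/3$. Projecting to the middle direction shows that a single branch has length less than $4$ in $B^2$. If both branches meet $B^2$, we argue as in \cite{Donato}. The length in the disk of radius $r$ is at most $4r+o(1)$ as $r\to\infty$, while the four arms outside $B^2$ contribute at least $4(r-1)$ plus a positive constant. This proves the claim.

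These families contain no double line, so they are continuous as varifolds. The $\|\cdot\|$-length of a member with Euclidean unit tangent $v$ is $\int(1+\varepsilon v_1^2)\,ds+O(\varepsilon^2)$. On the pairs of diameters, $\int v_1^2\,ds$ equals $1$ in the first family and $2$ in the second. By compactness, $\omega_3\le4+\varepsilon+o(\varepsilon)<d+D$ and $\omega_4\le4+2\varepsilon+o(\varepsilon)<2D$.

For the lower bound, fix $\varepsilon$ and take $\eta>0$ small. Apply Proposition \ref{count} with a single $t\in(\pi-\eta,\pi)$ and $u\in(2t-\eta,2t)$. It gives $\ind C_{R(t)\le u}\le3$. If $R_A(t)>u$ and $\sum_c\|c\|\le4+\eta$, then
$$4-2\eta\le\frac2\pi\sum_ct_c\le\sum_c2\sin\frac{t_c}2\le\sum_c\|c\|\le4+\eta.$$
It follows that $\sum_c\min\{t_c,\pi-t_c\}=O(\eta)$. For $\eta$ small, independently of $K$, the diagram $A$ then consists of two chords close to the minor axis and of other chords of small total angle. Its colourings are nearly constant, so $\int_ST\ne0$. Applying \eqref{LS} to $\int_ST$, we see that the sublevel set $\{\sum_c\|c\|\le4+\eta\}$ of $C^K$ has index at most $4$ for every $K$. By Theorem \ref{reduction}, $\omega_4\ge4+\eta>2d$.
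\end{proof}

\section{Appendix}\label{s5}

Here we prove Theorem \ref{reduction}. Crofton's formula says that the $\|\cdot\|$-length of a rectifiable set $\zeta\subset B^2$ is $\iint_{S\times S}\#(\zeta\cap\overline{ab})\,\rho(a,b)\,da\,db$. The density $\rho\ge0$ is symmetric and Lipschitz, and it equals $\frac18|\sin\frac{a-b}2|$ for the standard norm. In particular $\ell(A)=\iint r_A\,\rho$.

We discretize this formula. Divide $S$ into $N$ equal arcs, and choose a point $a_i$, called a \textit{station}, in each. Give the chord $w=\overline{a_ia_j}$ the weight $\mu_w=2(2\pi/N)^2\rho(a_i,a_j)$. The chords through a given point of $B^2$ correspond to a curve in $S\times S$ that meets $O(N)$ of the $N^2$ boxes. Hence
\begin{equation}\label{disc}
\sum_{w\text{ separates }z,z'}\mu_w=\|z-z'\|+O(1/N)\qquad(z,z'\in B^2).
\end{equation}

We also use cubes $[-1,1]^{\mathcal V}$, where $\mathcal V$ is a finite set of points called \textit{nodes}. A face is described by a sign vector $s:\mathcal V\to\{+,-,0\}$ whose zeros are the free coordinates. Its \textit{corners} are obtained by replacing the zeros by signs. For a corner $y$, let $\var_w(y)$ be the number of sign changes along the nodes of a chord $w$.

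\subsection{From Sweepouts to Diagrams}

\begin{proposition}\label{down}
If $L>\omega_p$, then $\ind C^K_{\ell\le L}>p$ for some $K$.
\end{proposition}

\begin{proof}
Fix $L'\in(\omega_p,L)$ and a mass continuous $p$-sweepout with masses less than $L'$. Triangulate its domain finely, and let $X$ be the $p$-skeleton, so that $\ind X>p$. Each vertex $v$ of $\widetilde X$ gives a function $u_v:B^2\to\{\pm1\}$ of bounded variation, with $u_{-v}=-u_v$. For adjacent $v,v'$, the set $\{u_v\ne u_{v'}\}$ has area and relative perimeter as small as we wish. After restricting to a slightly smaller disk of generic radius and rescaling, we may assume that the trace of each $u_v$ on $S$ has finitely many jumps, say at most $K_0$. Choose $K$ with $2K\ge(p+1)K_0+2p$.

Order the vertices of $X$. For a simplex $\sigma=(v_0,\dots,v_k)$ and a chord $w$, let $g_\sigma(w)$ be the total number of jumps along $w$ of the functions $u_{v_0}$ and $u_{v_0}u_{v_i}$, increased by $p$ if the $u_{v_i}$ do not all agree on $w$. In that case $w$ meets the boundary of one of the small sets above or lies inside one of them. So, for a fine triangulation, Crofton's formula gives $\iint g_\sigma\,\rho<L'$.

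Choose the stations independently and uniformly in their arcs. As $N\to\infty$, the sum $\sum_w\mu_wg_\sigma(w)$ converges to that integral in probability, as one sees by approximating $g_\sigma\rho$ in $L^1$ by continuous functions. Thus, for all large $N$, we can make these finitely many sums less than $L'$. Let the nodes be the stations and the crossing points of the chords between them. Almost surely, each $u_v$ has at each node a value that agrees with its restrictions to the chords, and to the circle, through that node.

Order the nodes $z_1,\dots,z_n$ by a generic linear function. Given $x\in\sigma$, divide $[0,1]$ into consecutive intervals whose lengths are the barycentric coordinates of $x$, and let $i(\eta)$ be the index of the interval containing $\eta$. Define
$$y_x(z_j)=n\int_{(j-1)/n}^{j/n}u_{v_{i(\eta)}}(z_j)\,d\eta.$$
This is an odd map from $\widetilde X$ to the cube, and the smallest face containing $y_x$ has dimension at most $p$. Each corner of that face has the form $z_j\mapsto u_{v_{i_j}}(z_j)$ with $i_j$ nondecreasing. The index $i_j$ changes at most $p$ times along a chord and at most $2p$ times along $S$. Hence the corner has $\var_w\le g_\sigma(w)$, and it has at most $2K$ sign changes along $S$. Let $Y$ be the union of these faces. It remains to find an odd map $Y\to\widetilde C_{\ell\le L}$.

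For a face $s$ of $Y$, let $V_s$ be the set of stations where $s\ne0$. In the graph formed by the chords, delete the nodes where $s=0$, and give each remaining edge $zz'$ the weight $[s(z)\ne s(z')]$. Add each gap of $V_s$ as an edge, weighted by the largest number of sign changes of a corner along it. By (P1) we get $r_s\in\cM(V_s)$. By (P2) it comes from a diagram $A_s$ with endpoints at the midpoints of the gaps. The weights of the gaps add up to at most $2K$, so $A_s\in\cD$. If $s'$ is a face of $s$, then $r_{s'}\le r_s$ on $V_s$.

Fix $\vartheta>0$ less than half the least distance between stations. Let $\widetilde C_s\subset\widetilde C$ consist of the coloured chains with $T=s$ on $V_s$, all of whose diagrams $A$ have their endpoints at distance at least $\vartheta$ from $V_s$ and satisfy $r_A\le r_s$ on $V_s$. These sets increase with the face $s$. They are contractible: first move all endpoints linearly to the midpoints of the gaps, after which every diagram is $\le A_s$, and then replace $\gamma$ by $A_s$ on $[\eta,1]$ as $\eta$ decreases to $0$.

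Finally, let $A$ be such a diagram and let $y$ be a corner of $s$. Then $r_A(w)\le\var_w(y)$, except for the at most $pN$ chords $w$ through a deleted node, where $r_A(w)\le K$. By \eqref{disc}, $\ell(A)\le L'+O(pK/N)<L$ for large $N$. The carrier lemma gives the required map.
\end{proof}

\subsection{A Contractible Set of Sign Patterns}

A \textit{wire system} $W$ is a finite set of chords of a convex domain, called \textit{wires}, with distinct ends and no three concurrent. Its nodes are the crossing points. A \textit{budget} $\beta$ assigns a sign $s_a$ to each end $a$, and an integer $k_w\equiv[s_a\ne s_{a^*}]\pmod 2$ to each wire $w=\overline{aa^*}$. Let $F(W,\beta)$ be the union of the faces of the cube all of whose corners have at most $k_w$ sign changes along each wire $w$, counting the signs at its ends.

\begin{lemma}\label{contr}
Let $V$ be a signed set of stations and $r\in\cM(V)$. Let $W$ have one wire for each pair of stations, with ends very close to them. Let $\beta$ be given by the signs of the stations and by $k_w=r(w)$. Then $F(W,\beta)$ is contractible.
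\end{lemma}

\begin{proof}
We compare $F$, for arbitrary $W$ and $\beta$, with a poset of metrics. For signs $\epsilon,\epsilon'$ put
$$\beta_w(\epsilon,\epsilon')=k_w+[\epsilon\ne s_a]+[\epsilon'\ne s_{a^*}].$$
Order the budgets by comparing these functions. Then $F(W,\beta)$ increases with $\beta$. Replace each end by three consecutive points with signs $+,-,+$, called its \textit{port}. Let $G(W,\beta)$ be the set of $r\in\cM(\text{all ports})$ such that $r(z,z')\le\beta_w(s(z),s(z'))$ whenever $z,z'$ lie in the two ports of a wire $w$.

We identify posets with their order complexes, and recall that comparable order-preserving maps are homotopic. The following operations on posets of metrics defined by upper bounds are homotopy equivalences.
\begin{itemize}
\item[(a)] Imposing $r(z,z')\le1$ for adjacent points $z,z'$. This follows from (P3), and it applies to any lower set.
\item[(b)] Forgetting a point $z$ adjacent to $z'$, provided that each bound $r(z,y)\le k$ is accompanied by a bound $r(z',y)\le k-[s(z)\ne s(z')]$. Indeed, let $\pi$ forget $z$, and let $\iota$ attach $z$ to $z'$ by an edge of weight $[s(z)\ne s(z')]$. Then $\pi\iota=\mathrm{id}$ and $\mathrm{id}\ge e_{zz'}\le\iota\pi$.
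\item[(c)] Forgetting points of the ports, provided that each port keeps a point with the sign of its end. By (b), both posets reduce to the one with a single such point in each port.
\end{itemize}
In the situation of the lemma, (c) and (a) reduce $G(W,\beta)$ to $\{r'\in\cM(V):r'\le r\}$, which has a greatest element. So it suffices to prove the following.

\medskip
\textit{Claim: For every $W$, the spaces $F(W,\beta)$ and $G(W,\beta)$ are connected by a zigzag of homotopy equivalences that is natural in $\beta$.}
\medskip

We use induction on the number of wires plus nodes. If $W$ is empty, both spaces are points. Suppose that a wire $w$ has adjacent ends, so that it has no nodes. If $k_w<0$, both spaces are empty. Otherwise, deleting $w$ does not change $F$, and it induces an equivalence on $G$ by (c), (a) and (b). So the induction applies.

If there is no such wire, then there is a node. Let $v$ be the leftmost node in a generic direction. The two wires through $v$ reach the boundary on its left at ends $a,b$, which are adjacent, since otherwise some wire between them would have adjacent ends. Write the cyclic order of the ends of these wires as $a,b,a^*,b^*$, and their budgets as $k_a,k_b$. Cutting the domain just to the right of $v$ gives a system $W'$ with one node less, in which $a,b$ are replaced by $b',a'$, in this order.

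For $\epsilon=\pm$, let $\beta^\epsilon$ be the budget on $W'$ with sign $\epsilon$ at $a',b'$ and with the numbers $k_a-[\epsilon\ne s_a]$ and $k_b-[\epsilon\ne s_b]$. These depend monotonically on $\beta$. Their minimum $\beta^0$ has signs $-s_a$ at $a'$ and $-s_b$ at $b'$, and the numbers $k_a-1$ and $k_b-1$. Using the coordinate $v$, we see that $F(W,\beta)$ is the double mapping cylinder of
$$F(W',\beta^+)\supset F(W',\beta^0)\subset F(W',\beta^-).$$
By induction, it is naturally equivalent to $G(W',\beta^+)\cup G(W',\beta^-)$.

Now place four ports in the order $a,b',a',b$, together with the ports of the other ends. For $j\in\{+,-,0\}$, let $G^j$ be the poset of metrics that satisfy the bounds of both $\beta$ and $\beta^j$. Then $G^0=G^+\cap G^-$. We show that the two natural restriction maps
$$G(W',\beta^+)\cup G(W',\beta^-)\longleftarrow G^+\cup G^-\longrightarrow G(W,\beta)$$
are equivalences.

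For the left map, it is enough to treat each $G^j$. Keep one point in each port by (c), and apply (a) to the three adjacent pairs in $a,b',a',b$. The number of sign changes in $(a,b',a')$ is exactly the amount by which $\beta^j$ lowers $k_a$, and likewise for $(b',a',b)$ and $k_b$. So the bounds at $a$ and $b$ follow from the triangle inequality. We drop them and forget $a,b$ by (b).

For the right map, suppose first that $s_a=s_b=\epsilon$. Then the union is $G^\epsilon$, and (c) and (a) identify the four ports with one point, where the bounds of $\beta$ and $\beta^\epsilon$ coincide.

Suppose next that $s_a=+$ and $s_b=-$. The opposite case is the same with all signs reversed, since a port contains its two signs in both orders. By (c), keep the points
$$a^+,\ b'^+,\ b'^-,\ a'^+,\ a'^-,\ b^-$$
and one point in each other port. By (a), identify the first two with a point $a$ and the last two with a point $b$. In each $G^j$ we can now forget the two middle points by (b). In $G^+$ use the neighbour $a$ twice, in $G^-$ use $b$ twice, and in $G^0$ use $a$ for $b'^-$ and $b$ for $a'^+$. Let $G$ denote $G(W,\beta)$ with one point kept in each port. What remains of $G^\pm$ is
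$$Q^\pm=\{r\in G:\ r(a,b^*)\le k_b\mp1,\ \ r(b,a^*)\le k_a\pm1\},$$
and what remains of $G^0$ is $Q^+\cap Q^-$. Let $r\in G$ have $r(a,b)=1$. Then $r(a,b^*)\le k_b+1$ and $r(b,a^*)\le k_a+1$, while \eqref{Kal} gives $r(a,b^*)+r(b,a^*)\le k_a+k_b$. By parity, $r\in Q^+\cup Q^-$. Hence, by (a), the inclusion $Q^+\cup Q^-\subset G$ is an equivalence. This proves the Claim.
\end{proof}

\subsection{From Diagrams to Sweepouts}

Together with Proposition \ref{down}, the next result proves Theorem \ref{reduction}.

\begin{proposition}
If $\ind C^K_{\ell\le L}>p$, then $\omega_p\le L$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. Implied constants depend only on $p$, $K$ and the norm.

\medskip
\textbf{Step 1:} \textit{An odd map into a cube.}

Call two coloured diagrams \textit{$\delta$-close} if their colourings and their functions $r$ agree outside the $\delta$-neighbourhood of their endpoints. Each $\gamma\in\widetilde C_{\ell\le L}$ has an open neighbourhood, disjoint from its opposite, in which every chain has an element $\delta$-close to $\tp\gamma$. Take a finite symmetric cover by such neighbourhoods, and let $\widetilde X$ be the $p$-skeleton of its nerve. A partition of unity gives an odd map to the nerve, so $\ind X>p$.

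Each vertex $v$ carries a coloured diagram $A_v$ with $\ell(A_v)\le L$. For each simplex $\sigma$ there are pairwise comparable diagrams $B_v^\sigma$, $v\in\sigma$, with a common colouring, such that $B_v^\sigma$ is $\delta$-close to $A_v$. We make all choices equivariantly. Let $E_\sigma\subset S$ be the $\delta$-neighbourhood of the endpoints of all $A_v$ and $B_v^{\sigma'}$ with $v\in\sigma'\subset\sigma$. It is a union of $O(1)$ arcs of length $2\delta$. Outside $E_\sigma$, the diagrams $A_v$, $v\in\sigma$, have the same colouring, and one of them, say $A_\sigma$, has the largest function $r$.

Take $N>1/\delta$ equally spaced stations that avoid all these endpoints. Let $W$ be as in Lemma \ref{contr}, with the ends ordered so that any two wires at the same station cross. Each wire keeps the weight of its pair of stations, and \eqref{disc} still holds. Fix even numbers $K_i\geq0$ with $K_{i+1}\ge K+2K_i+2$. Sign the stations by the colouring of $A_\sigma$, and put
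$$r^\sigma(a,b)=r_{A_\sigma}(a,b)+K_{\dim\sigma}\big([a\in E_\sigma]+[b\in E_\sigma]\big)\qquad(a\ne b).$$
This metric satisfies \eqref{Kal}, and the corresponding budgets $\beta^\sigma$ increase with $\sigma$. Moreover, $\sum_w\mu_wr^\sigma(w)\le L+O(\delta)$. By Lemma \ref{contr} and the carrier lemma, there is an odd cellular map sending each $\sigma$ into $F(W,\beta^\sigma)$. Its image lies in a symmetric union $Y$ of faces of dimension at most $p$, all of whose corners satisfy
\begin{equation}\label{cost}
\sum_w\mu_w\var_w\le L+O(\delta).
\end{equation}

\medskip
\textbf{Step 2:} \textit{Straightening the curves.}

Let $\Omega$ be the convex hull of the ends of the wires. The wires cut $\Omega$ into convex polygons, which have diameter $O(1/N)$ by \eqref{disc}. Triangulate each polygon by a zigzag of diagonals, so that every vertex has degree at most $12$. Give each end the coordinate of the nearest node on its wire. Let $D_z$ be the closed star of a vertex $z$ in the barycentric subdivision.

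For a corner $y$, let $U(y)$ be the union of the $D_z$ with $y(z)=+$. Its relative boundary in $\Omega$ is a disjoint union of loops and of arcs ending on $\partial\Omega$, and it crosses each wire $w$ exactly $\var_w(y)$ times. For a component or a subarc $\zeta$, let $\mu(\zeta)$ be the total weight of its crossings. By \eqref{disc}, the ends of an arc $\zeta$ are at distance at most $\mu(\zeta)+O(1/N)$.

For a face $s$ of $Y$, let $Z_s$ be the union of the at most $5p$ cells $D_z$ with $s(z)=0$. Outside $Z_s$, all corners of $s$ give the same loops and arcs. Define a map $\phi_s=\phi_{-s}:\Omega\to\Omega$, affine on the simplices of the subdivision, as follows.
\begin{itemize}
\item Each component of $Z_s$, and each of these loops, goes to one of its own points.
\item The vertices in $\partial\Omega\setminus Z_s$ are fixed.
\item Each of these arcs goes with constant speed to the segment between the images of its ends.
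\item The remaining vertices are fixed.
\end{itemize}

For $y\in Y$ and $0<\eta<1$, let $s_\eta(y)$ be the face whose sign at $z$ is that of $y(z)$ if $|y(z)|>\eta$, and $0$ otherwise. Let $\hat y$ be a corner that has the sign of $y$ wherever $y\ne0$. Put
$$\phi_y=\int_0^1\phi_{s_\eta(y)}\,d\eta,$$
and let $\Psi(y)$ be the mod 2 chain $(\phi_y)_\#U(\hat y)$ restricted to the disk $B_{1-\delta}$.

If $y(z)=0$, then $\phi_y$ is constant on $D_z$. So $\Psi(y)$ does not depend on the choice of $\hat y$, and it is continuous in $y$. Since $\phi_y$ moves $\partial\Omega$ by $O(1/N)$, it has degree one over $B_{1-\delta}$ for large $N$. Hence $\Psi(-y)$ is the complement of $\Psi(y)$. The relative boundaries of these sets therefore form a $p$-sweepout of $B_{1-\delta}$, parametrized by $X$. They consist of a bounded number of segments, so there is no concentration of mass.

To estimate the mass, let $s$ be the smallest face containing $y$, and let $\zeta$ be a component of the relative boundary of $U(\hat y)$. Only $O(1)$ components meet $Z_s$, and each set $Z_{s_\eta(y)}\subset Z_s$ cuts them into $O(1)$ arcs. For such a $\zeta$, every curve $\phi_{s_\eta(y)}\circ\zeta$ has length at most $\mu(\zeta)+O(1/N)$. By convexity of the length, so does $\phi_y\circ\zeta$.

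If $\zeta$ misses $Z_s$, then $\phi_y\circ\zeta$ is a point or the segment between the ends of $\zeta$ on $\partial\Omega$. If this segment meets $B_{1-\delta}$, its length is at least a constant times $\delta$, and so it is at most $(1+O(1/(\delta N)))\mu(\zeta)$. Summing over $\zeta$ and using \eqref{cost}, we bound the mass by
$$\big(1+O(1/(\delta N))\big)\big(L+O(\delta)\big)+O(1/N).$$
We rescale $B_{1-\delta}$ to $B^2$, let $N\to\infty$, and then let $\delta\to0$.
\end{proof}

\end{document}
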